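\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\E}{\mathcal E}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\q}{\mathfrak q}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{Persistent singular sets of harmonic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a harmonic map which is conically singular along a submanifold, of any dimension and of any codimension at least $3$, survives small perturbations of the domain metric, provided that its links are integrable and of least Morse index and that the map is non-degenerate. For radial and Hopf singularities, non-degeneracy can always be achieved by an arbitrarily small change of metric which keeps the map harmonic.

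We then show that every homotopy class of maps with such singularities contains a persistent harmonic map for some metric, and that every Lefschetz pencil is one. Finally, we prove that generic regularity fails for the eigenvalue optimisation problem of Karpukhin and Stern on every closed manifold of dimension at least $7$: for an open set of metrics, the maximiser is unique and is singular along a submanifold of codimension $7$.
\end{abstract}

\tableofcontents

\section{Introduction and background}

\subsection{Context and main results}

The singular set of an energy-minimising map has codimension at least $3$ \cite{SU}, and it need not be discrete once the domain has dimension at least $4$. A basic problem is to tell the singular sets which are accidents of a particular metric from those which occur for an open set of metrics.

Smooth non-degenerate harmonic maps persist by a theorem of Eells--Lemaire \cite{EL}. For isolated singularities, Hardt--Lin \cite{HL2} proved stability for minimisers from three-dimensional domains to $\Sp^2$. Recently, Gutwein--Langlais \cite{GL} obtained a deformation theorem for isolated conical singularities in dimension $m\geq4$, when the links are integrable and have Morse index $m$. Their theorem needs a non-degeneracy condition, which they expect to be generic and which they verify for three families of symmetric examples. In the opposite direction, Li \cite{Li} showed that in the first dimension where singularities occur, generic boundary data only allow links of least index. For singular sets of positive dimension, Hardt--Mou \cite{HM} studied perturbations which keep the singular set fixed.

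Our first theorem lets a singular set of any dimension move with the metric. The terminology is explained in Sections \ref{sec:background} and \ref{sec:admissible}. In particular, $T_y$ is the space of variations of the link $\varphi_y$ induced by translations.

\begin{thm}\label{thm:def}
Let $(M,g)$ and $(N,h)$ be closed connected Riemannian manifolds, and let $\Sigma\subset M$ be a non-empty closed submanifold whose components have codimension at least $3$. Let $u\colon M\setminus\Sigma\to N$ be a harmonic map which is conically singular along $\Sigma$, with links $\{\varphi_y\}_{y\in\Sigma}$. Assume that there is a smooth vector bundle $K\to\Sigma$ of finite rank, whose fibre $K_y\subset C^\infty(\varphi_y^*TN)$ is $L^2$-orthogonal to $T_y$, such that:
\begin{enumerate}
\item The Jacobi operator $J^{\varphi_y}$ is positive definite on $(T_y\oplus K_y)^\perp$.
\item $K$ is tangent to a smooth family of balanced harmonic deformations of the links.
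\end{enumerate}
Assume also that $u$ is non-degenerate:
\begin{enumerate}
\item[3.] Every admissible Jacobi field of $u$ is the pull-back of a Killing field of $N$.
\end{enumerate}
Then for every smooth metric $\tilde g$ sufficiently $C^3$-close to $g$, there are a $C^{1,\alpha}$-diffeomorphism $f$ of $M$ and a stationary harmonic map $\tilde u\colon(M,\tilde g)\to N$ whose singular set is $f(\Sigma)$. As $\tilde g\to g$, we have $f\to\mathrm{id}$ in $C^{1,\alpha}$ and
\begin{equation}\label{eq:close}
\sup\big(|\tilde u\circ f-u|+\operatorname{dist}(\cdot,\Sigma)\,|d(\tilde u\circ f)-du|\big)\to0 .
\end{equation}
\end{thm}

When $\Sigma$ is finite and $\dim M\geq4$, conditions 1 and 2 are the hypotheses of \cite{GL} on the tangent maps, and condition 3 follows from their non-degeneracy condition. The theorem also covers codimension $3$, which is excluded in \cite{GL} and is the codimension of the top stratum for minimisers into $\Sp^2$.

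The main difficulty is that moving $\Sigma$ costs derivatives. We avoid this loss by smoothing the displacement of $\Sigma$ at the scale of the distance to $\Sigma$. This device is familiar from free boundary problems, and Parker \cite{Par} used a version of it for $\mathbb Z_2$-harmonic spinors. The linearised operator then splits into three blocks, which can be inverted by elementary means. Such a splitting, including the Neumann condition in codimension $3$, appears in work of Halavati--Spolaor \cite{HS} on the regularity of a given singular stratum. We also refer to \cite{HS} for an account of a Nash--Moser construction of Mazzeo--Parker for minimal submanifolds.

The remaining results concern the targets $\Sp^k$ ($k\geq2$) and $\CP^k$ ($k\geq1$) with their standard metrics. We call a link \emph{standard} if it is an isometry onto $\Sp^k$ (\emph{radial type}), or an isometry onto $\Sp^{2k+1}$ followed by the Hopf fibration (\emph{Hopf type}). For the target $\CP^1$, which we identify with $\Sp^2$ up to scale, a link of Hopf type may also be followed by any M\"obius transformation.

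\begin{thm}\label{thm:dense}
Let $u$ be harmonic for $g$ and conically singular along $\Sigma$, with standard links. Then there are metrics arbitrarily $C^\infty$-close to $g$, and equal to $g$ near $\Sigma$, for which the same map $u$ is harmonic and satisfies all the assumptions of Theorem \ref{thm:def}.
\end{thm}

This applies to the three families of \cite{GL}, now with metrics arbitrarily close to the round or Fubini--Study metrics. It also applies to every holomorphic pencil with transversely cut out, non-empty base locus on a compact K\"ahler manifold.

Next, we show that topology puts no further restriction on persistent singular sets. A smooth map $M\setminus\Sigma\to N$ has \emph{standard singularities} if near each component of $\Sigma$ it has the form $s/|s|$ or $[s]$, where $s$ vanishes transversely along that component. Here $s$ is respectively a map to $\R^{k+1}$ or a section of $L^{\oplus(k+1)}$ for a complex line bundle $L$.

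\begin{thm}\label{thm:exist}
Let $u_0\colon M\setminus\Sigma\to\Sp^k$ or $\CP^k$ have standard singularities.
\begin{enumerate}
\item[(i)] The map $u_0$ is homotopic to a map $u$ which is harmonic and satisfies the assumptions of Theorem \ref{thm:def} for some metric on $M$. Near each component of $\Sigma$, the maps $u$ and $u_0$ differ by an isometry of the target.
\item[(ii)] If $u_0$ is a Lefschetz pencil, one can take $u=u_0$.
\end{enumerate}
\end{thm}

Part (i) is a singular counterpart of the theorem of Eells--Ferreira \cite{EF}. By part (ii) and Donaldson's theorem \cite{Don}, every closed symplectic manifold of dimension at least $4$ has an open set of metrics admitting a stationary harmonic map to $\Sp^2$ with Hopf singularities along a submanifold of codimension $4$.

Both theorems use the linearity of the harmonic map equation in $g^{-1}\otimes\vol_g$. Where $u$ is a submersion, this linear equation is underdetermined and can be solved with compact support. The idea is in the spirit of Calabi's work on harmonic one-forms \cite{Cal} and of Corvino's gluing method \cite{Cor}.

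Our main application is to a variational problem in which neither the singular set nor the dimension of the target is prescribed. For a non-zero density $0\leq\mu\in L^1(M)$, let $\lambda_1(\mu)$ be the infimum of $\int|d\psi|^2/\int\mu\psi^2$ over the bounded $\psi\in H^1(M)$ with $\int\mu\psi=0$. Karpukhin--Stern \cite{KS} studied the problem of maximising $\lambda_1(\mu)\int\mu$. By their work and that of Vinokurov \cite{Vin}, the maximum is attained by the energy density of a harmonic map to a sphere, whose singular set has codimension at least $7$. Vinokurov also found singular maximisers for higher eigenvalues of round spheres. One could hope that such singularities disappear for generic metrics, as they do for generic Dirichlet data on $7$-dimensional domains with target $\Sp^k$, $k\geq7$ \cite{Li}. They do not.

\begin{thm}\label{thm:eigen}
Let $M$ be a closed connected manifold. Let $F\subset M$ be a compact connected submanifold of codimension $k\geq6$, with trivial normal bundle and non-empty boundary $\Sigma$. There is a non-empty $C^3$-open set of smooth metrics on $M$ for which $\lambda_1(\mu)\int\mu$ has exactly one maximiser up to scaling. This maximiser is the energy density of a harmonic map to $\Sp^k$, and it blows up like the inverse square of the distance along a $C^1$-submanifold isotopic to $\Sigma$.
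\end{thm}

Taking for $F$ a disc of codimension $6$ shows that the bound $n-7$ on the dimension of the singular set is attained for an open set of metrics on every closed manifold of dimension $n\geq7$.

\begin{rem}
We do not study the regularity of $f(\Sigma)$ beyond $C^{1,\alpha}$, and the maps of Theorem \ref{thm:exist} are not claimed to be minimising. Nor do we prove the converse statement that every singularity which occurs for a generic metric is of the kind considered here.
\end{rem}

\paragraph{Organisation of the paper.}
\begin{itemize}
\item Section \ref{sec:background} fixes notations and defines conical singularities along a submanifold.
\item Section \ref{sec:linear} develops the Fredholm theory of the Jacobi operator.
\item Section \ref{sec:deformation} sets up the non-linear problem and proves Theorem \ref{thm:def}.
\item Section \ref{sec:links} checks conditions 1 and 2 for standard links.
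\item Section \ref{sec:examples} proves Theorems \ref{thm:dense} and \ref{thm:exist}.
\item Section \ref{sec:eigen} proves Theorem \ref{thm:eigen}.
\end{itemize}

\subsection{Background}\label{sec:background}

\subsubsection{Definitions and notations}

We embed $N$ isometrically in a Euclidean space. We write $\Pi$ for the nearest point projection onto $N$ and $\pi_u$ for the orthogonal projection onto $u^*TN$. The tension field is $\tau_g(u)=\tr_g\nabla du$, and the Jacobi operator of a harmonic map is
\[
JW=\nabla^*\nabla W-\tr_g\mathrm{Rm}_h(W,du)du .
\]
The linearisation of $\tau_g$ at $u$ is $-J$. For any smooth map $u$, the stress-energy tensor $\mathcal S=\frac12|du|^2g-u^*h$ and every Killing field $\xi$ of $N$ satisfy
\begin{equation}\label{eq:cons}
\dv\mathcal S=-\langle\tau_g(u),du\rangle,\qquad \dv\langle du,\xi\circ u\rangle=\langle\tau_g(u),\xi\circ u\rangle .
\end{equation}
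A weakly harmonic map is \emph{stationary} if $\dv\mathcal S=0$ in the sense of distributions.

\subsubsection{Conical singularities along a submanifold}

We write $m$ for the codimension of the component of $\Sigma$ under consideration, $\nu$ for its normal bundle and $Y$ for the unit sphere bundle of $\nu$. We identify a neighbourhood of $\Sigma$ with a disc bundle in $\nu$ by the normal exponential map. After scaling $g$, we may take its radius to be $5$. A local orthonormal frame of $\nu$ gives coordinates $(y,x)$, and lower-case indices $i,j,l$ refer to $x\in\R^m$. In these coordinates $g_{ij}=\delta_{ij}+O(|x|^2)$, and the mixed coefficients of $g$ are $O(|x|)$. We put $x=\rho\omega$ with $|\omega|=1$, and we extend $\rho$ smoothly to $M\setminus\Sigma$ so that $\rho>4$ outside the tube of radius $4$.

The space $C^{j,\alpha}_\delta$ consists of the functions $v$ on $M\setminus\Sigma$ such that $\rho^{-\delta}v$ is uniformly bounded in $C^{j,\alpha}$ on the unit balls of the complete metric $\rho^{-2}g$. We set $C^\infty_\delta=\bigcap_jC^{j,\alpha}_\delta$. For tensors on $M$ we use components in smooth frames of $M$, and we regard sections of $u^*TN$ as vector-valued functions.

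\begin{Def}
A smooth map $u\colon M\setminus\Sigma\to N$ is \emph{conically singular along $\Sigma$} if $u-\varphi\in C^\infty_\beta$ near $\Sigma$, for some $\beta\in(0,1]$ and some smooth map $\varphi\colon Y\to N$ extended independently of $\rho$. The restrictions $\varphi_y\colon Y_y\to N$ are the \emph{links}, and we require them to be non-constant.
\end{Def}

If $u$ is harmonic, rescaling shows that its links are harmonic. For $a\in\nu_y$, let $t(a)$ be the restriction to $Y_y$ of the derivative $a^i\partial_i\varphi_y$. Since $\rho^{-1}t(a)$ is a Jacobi field of the cone,
\begin{equation}\label{eq:transl}
J^{\varphi_y}t(a)=-(m-3)\,t(a).
\end{equation}
The map $t$ is injective, because a homogeneous map of degree zero which is smooth away from the origin and invariant along a line is constant. We set $T_y=t(\nu_y)$.

A link is \emph{balanced} if $\int_{Y_y}|d\varphi_y|^2\omega=0$. Condition 2 of Theorem \ref{thm:def} means that there are balanced harmonic maps $\Phi(p)\colon Y_y\to N$, depending smoothly on $y$ and on small $p\in K_y$, such that $\Phi(0)=\varphi_y$ and $\frac{d}{ds}\big|_{s=0}\Phi(sp)=p$. In particular $K_y\subset\ker J^{\varphi_y}$.

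\section{Analysis in weighted spaces}\label{sec:linear}

In this section $u$ satisfies conditions 1 and 2 of Theorem \ref{thm:def}. We define the admissible variations in Section \ref{sec:admissible}, invert a model operator in Section \ref{sec:model}, and deduce the Fredholm property in Section \ref{sec:fredholm}.

\subsection{Admissible variations}\label{sec:admissible}

Let $P_y=(T_y\oplus K_y)^\perp$. By compactness of $\Sigma$, there is $\lambda>0$ such that $J^{\varphi_y}\geq\lambda$ on $P_y$ for all $y$. We fix $\alpha$ with
\begin{equation}\label{eq:alpha}
0<\alpha<\beta,\qquad \alpha(\alpha+m-2)<\lambda .
\end{equation}
The spaces $L^2(\varphi_y^*TN)$ form a Hilbert bundle over $\Sigma$. Differentiation along horizontal lifts to $Y$ gives it a metric connection. Let $D$ be the diagonal part of this connection for the splitting $T\oplus K\oplus P$. The two connections differ by fibrewise operators of finite rank with smooth kernels. We use $t$ to transfer $D$ and the $L^2$-metric from $T$ to $\nu$.

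For a section $b$ of a Euclidean vector bundle with metric connection $D$ over $\Sigma$, define
\[
(\E b)(\rho,y)=\chi(\rho)\,\big(e^{-\rho^2D^*D}b\big)(y),
\]
where the cut-off function $\chi$ is $1$ on $[0,3]$ and $0$ on $[4,\infty)$. For $b\in C^{l,\alpha}$ and $j>l$, the $j$-th derivatives of $e^{-sD^*D}b$ are $O(s^{(l+\alpha-j)/2})$. Hence for $p\in C^{0,\alpha}$ and $a\in C^{1,\alpha}$, the sections $\E p$, $\E a$ and $\partial\E a$ are bounded, and
\begin{equation}\label{eq:ext}
\partial\E p\in C^\infty_{\alpha-1},\qquad \partial_\rho\E a\in C^\infty_\alpha,\qquad \partial^2\E a\in C^\infty_{\alpha-1},
\end{equation}
with bounds linear in the norms of $p$ and $a$. Here $\partial$ is any derivative in $(y,x)$ of the components in a frame over $\Sigma$. When $p$ is a section of $K$, we also regard $\E p$ as the section $(\rho,y,\omega)\mapsto(\E p)(\rho,y)(\omega)$ of $\varphi^*TN$.

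\begin{Def}
Let
\[
\X=C^{1,\alpha}(\Sigma,\nu)\oplus C^{0,\alpha}(\Sigma,K)\oplus C^{2,\alpha}_\alpha(u^*TN),\qquad \Y=C^{0,\alpha}_{\alpha-2}(u^*TN).
\]
The \emph{admissible variations} of $u$ are the sections
\[
W_\zeta=du(\E a)+\pi_u\E p+v,\qquad \zeta=(a,p,v)\in\X,
\]
where $\E a$ is viewed as a vector field tangent to the fibres of $\nu$.
\end{Def}

Admissible variations are $O(\rho^{-1})$. The map $\zeta\mapsto W_\zeta$ is injective: the limit of $\rho W_\zeta$ at $\Sigma$ is $t(a)$, and if $a=0$ the limit of $W_\zeta$ is $p$. Condition 3 of Theorem \ref{thm:def} is required for one exponent $\alpha$ satisfying \eqref{eq:alpha}.

\subsection{The model operator}\label{sec:model}

On sections of $\varphi^*TN$ over the tube, consider
\[
J_0=-\partial_\rho^2-\frac{m-1}{\rho}\partial_\rho+\rho^{-2}J^{\varphi_y}+D^*D .
\]
It preserves the splitting $T\oplus K\oplus P$. It is the sum of an elliptic differential operator with scalar symbol and of fibrewise integral operators of order at most one. The usual elliptic estimates therefore hold on unions of spheres $\{\rho\}\times Y_y$, uniformly after rescaling by $\rho$. By \eqref{eq:transl}, for $\rho$-dependent sections $b$ of $\nu$ and $c$ of $K$,
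\begin{equation}\label{eq:blocks}
\begin{aligned}
J_0\big(\rho^{-1}t(b)\big)&=\rho^{-1}t\Big(-b_{\rho\rho}-\frac{m-3}\rho b_\rho+D^*Db\Big),\\
J_0c&=-c_{\rho\rho}-\frac{m-1}\rho c_\rho+D^*Dc .
\end{aligned}
\end{equation}
These are the Laplacians of $\Sigma\times\R^{m-2}$ and $\Sigma\times\R^m$ acting on radial sections. For $m=3$, radial means even.

Let $A=\{0<\rho\leq2\}$, and define $\X_A$ like $\X$, with $v$ a section of $\varphi^*TN$ over $A$. Put $W^0_\zeta=\rho^{-1}t(\E a)+\E p+v$.

\begin{lem}\label{lem:model}
For every $\Lambda\geq0$, the map $\zeta\mapsto\big((J_0+\Lambda)W_\zeta^0,\;W^0_\zeta|_{\rho=2}\big)$ is an isomorphism from $\X_A$ onto $C^{0,\alpha}_{\alpha-2}(A)\oplus C^{2,\alpha}(\{\rho=2\})$.
\end{lem}

\begin{proof}
The map is bounded by \eqref{eq:ext} and \eqref{eq:blocks}. It suffices to solve $(J_0+\Lambda)W=H$ uniquely in each block, with zero boundary values. For existence it is enough to find a solution with $v=O(\rho^\alpha)$, since the rescaled Schauder estimates then give $v\in C^{2,\alpha}_\alpha$.

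We use the classical potential estimate in dimension $d$: for $j=0,1$, if the integral of $|H|$ over every ball of radius $r$ is $O(r^{d-2+j+\alpha})$, then the Green potential of $H$ is of class $C^{j,\alpha}$.

\emph{The block $T$.} Write $W=\rho^{-1}t(b)$. The equation for $b$ is a Dirichlet problem on $\Sigma\times\mathbb B_2^{m-2}$ with right-hand side $O(\rho^{\alpha-1})$. Since $m-2\geq1$, the estimate applies with $j=1$ and gives a radial solution $b\in C^{1,\alpha}$. Let $a=b|_\Sigma$. By symmetry $b_\rho=0$ on $\Sigma$, so $b-\E a=O(\rho^{1+\alpha})$, as required. Conversely, an element of the kernel in this block gives a section $b$ which is $C^1$ across $\Sigma$. It is then a weak solution of the homogeneous Dirichlet problem, so it vanishes.

\emph{The block $K$.} The right-hand side is $O(\rho^{\alpha-2})$ on $\Sigma\times\mathbb B^m_2$. The estimate applies with $j=0$ and gives a radial solution $c\in C^{0,\alpha}$. With $p=c|_\Sigma$ we get $c-\E p=O(\rho^\alpha)$. A bounded solution of the homogeneous problem extends across $\Sigma$, so it vanishes.

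\emph{The block $P$.} By the Lax--Milgram theorem there is a $P$-valued solution $W$ on $\{\varepsilon\leq\rho\leq2\}$ with zero boundary values. By Kato's inequality, $\psi(\rho,y)=\|W\|_{L^2(Y_y)}$ satisfies, weakly,
\[
\Big(-\partial_\rho^2-\frac{m-1}\rho\partial_\rho+d_\Sigma^*d_\Sigma+\frac\lambda{\rho^2}\Big)\psi\leq C\rho^{\alpha-2}.
\]
By \eqref{eq:alpha}, the operator on the left maps $\rho^\alpha$ to a positive multiple of $\rho^{\alpha-2}$. The maximum principle gives $\psi\leq C'\rho^\alpha$ independently of $\varepsilon$. Elliptic estimates then give a solution $W=O(\rho^\alpha)$ in the limit $\varepsilon\to0$. For an element of the kernel, $\psi$ is a subsolution which tends to zero at both ends, so it vanishes.
\end{proof}

\subsection{Mapping properties of the Jacobi operator}\label{sec:fredholm}

After scaling $g$ again, $u$ is close to $\varphi$ on the tube. We identify $u^*TN$ with $\varphi^*TN$ there by parallel transport along short geodesics. Then $W^0_\zeta$ and the operator $J_1=\chi J_0+(1-\chi)J$ are defined on $M\setminus\Sigma$. Put
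\[
L\zeta=JW_\zeta,\qquad L_1\zeta=J_1W^0_\zeta .
\]

\begin{lem}\label{lem:compare}
The difference $L-L_1$ is bounded from $\X$ to $C^{0,\alpha}_{\beta-2}$. In particular $L\colon\X\to\Y$ is bounded.
\end{lem}

\begin{proof}
Since $u-\varphi\in C^\infty_\beta$ and $\beta\leq1$, the operator $J-J_0$ maps $C^{2,\alpha}_\delta$ to $C^{0,\alpha}_{\delta+\beta-2}$ near $\Sigma$. Also $\pi_u\E p-\E p\in C^\infty_\beta$. This deals with $v$ and $p$.

For $X=\E a=b^i\partial_i$, the Weitzenb\"ock formula for the harmonic map $u$ gives
\[
J(du(X))=-du\big(\tr\nabla^2X+\mathrm{Ric}\,X\big)-2\sum_I\nabla du(e_I,\nabla_{e_I}X),
\]
where $e_I$ is an orthonormal frame. We compute modulo $C^{0,\alpha}_{\beta-2}$, using \eqref{eq:ext}. The tensor $\nabla X$ is bounded, and $\nabla_jX^i=\omega_jb^i_\rho+O(\rho)$. The components of $\nabla du$ with a $y$-index are negligible. The others may be replaced by those of the Hessian of the cone, for which $\omega^j\nabla_j\partial_i\varphi=-\rho^{-1}\partial_i\varphi$. Finally,
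\[
\tr\nabla^2X=b_{\rho\rho}+\tfrac{m-1}\rho b_\rho-D^*Db+O(1)=O(\rho^{\alpha-1}),
\]
so $du$ may be replaced by $d\varphi$ in the first term. What remains is the first line of \eqref{eq:blocks}.
\end{proof}

\begin{prop}\label{prop:fredholm}
The operator $L\colon\X\to\Y$ is Fredholm, of non-negative index.
\end{prop}

\begin{proof}
We treat $L_1$ first. Choose $\Lambda$ so large that the Dirichlet problems for $J_1+\Lambda$ on $\{\rho\geq1\}$ and on $\{1\leq\rho\leq2\}$ are uniquely solvable. Let $H\in\Y$ and $b\in C^{2,\alpha}(\{\rho=1\})$. Solve $(J_1+\Lambda)W=H$ on $\{\rho\geq1\}$ with boundary value $b$. Use the trace of this solution at $\rho=2$ as boundary value in Lemma \ref{lem:model}, and restrict the new solution to $\rho=1$. The result has the form $\mathcal Kb+\mathcal RH$, with $\mathcal R$ bounded and $\mathcal K$ compact by interior regularity.

The two solutions agree on the overlap exactly when $(1-\mathcal K)b=\mathcal RH$. Hence the kernel of $\zeta\mapsto(J_1+\Lambda)W_\zeta^0$ is isomorphic to $\ker(1-\mathcal K)$. Its range is $\mathcal R^{-1}(\operatorname{im}(1-\mathcal K))$, which is closed and has codimension at most $\dim\ker(1-\mathcal K)$. The map $\zeta\mapsto W^0_\zeta\in\Y$ is compact, since it factors through $C^{2,\alpha}_{-1}$. Thus $L_1$ is Fredholm of non-negative index.

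Now let $L'$ be a convex combination of $L$ and $L_1$. We write $|\zeta|_c$ for various seminorms which are compact relative to the norm of $\X$. They include the $C^0$-norms of $a$ and $p$, which control $\E a$ and $\E p$ away from $\Sigma$. The Fredholm property of $L_1$, Lemma \ref{lem:compare} and the interior Schauder estimate give respectively
\begin{align*}
\|\zeta\|&\leq C\|L_1\zeta\|+|\zeta|_c,\\
\|(L'-L_1)\zeta\|&\leq C\varepsilon^{\beta-\alpha}\|\zeta\|+C_\varepsilon\|v\|_{C^{2,\alpha}(\rho\geq\varepsilon)}+|\zeta|_c,\\
\|v\|_{C^{2,\alpha}(\rho\geq\varepsilon)}&\leq C_\varepsilon\|L'\zeta\|+|\zeta|_c .
\end{align*}
For small $\varepsilon$ these combine to $\|\zeta\|\leq C\|L'\zeta\|+|\zeta|_c$. So the segment from $L_1$ to $L$ consists of semi-Fredholm operators, and the index is constant along it.
\end{proof}

\section{The deformation theorem}\label{sec:deformation}

In Section \ref{sec:moving} we integrate the admissible variations to a family of singular maps whose tension lies in $\Y$. In Section \ref{sec:conservation} we show that no stress escapes through $\Sigma$, which identifies the cokernel of $L$. Theorem \ref{thm:def} is proved in Section \ref{sec:proof}.

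\subsection{Moving the singular set}\label{sec:moving}

Let $\zeta=(a,p,v)\in\X$ be small and let $\tilde g$ be $C^3$-close to $g$. At the point $(y,-a(y))$, regard $x\in\nu_y$ as a vector tangent to the fibre. Write $\langle S_yx,x\rangle$ for the squared $\tilde g$-length of its component normal to the graph of $-a$. With $B=S^{-1/2}-1\in C^{0,\alpha}(\Sigma,\operatorname{End}\nu)$, define
\[
f(y,x)=\big(y,\ x+(\E B)x-\E a\big),\qquad G=f^*\tilde g,\qquad w=\Pi\big(u+\Phi(\E p)-\varphi+v\big).
\]
Outside the tube, $f$ is the identity and $w=\Pi(u+v)$. Our candidate solution is $\tilde u=w\circ f^{-1}$.

By \eqref{eq:ext}, $\partial f$ is bounded and $\partial^2f\in C^\infty_{\alpha-1}$. So $f$ is a $C^{1,\alpha}$-diffeomorphism close to the identity, smooth away from $\Sigma$. Along $\Sigma$, its differential acts on the fibres of $\nu$ by $S^{-1/2}$. Hence $G$ induces the original metric on $TM|_\Sigma/T\Sigma=\nu$, which means that $G^{ij}=\delta^{ij}$ on $\Sigma$. Therefore $G$ is continuous on $M$, and
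\begin{equation}\label{eq:G}
\partial G\in C^{0,\alpha}_{\alpha-1},\qquad G^{ij}-\delta^{ij}\in C^{1,\alpha}_\alpha .
\end{equation}

\begin{prop}\label{prop:tension}
The formula $\mathcal T(\zeta,\tilde g)=\pi_u\tau_G(w)$ defines a $C^1$-map from a neighbourhood of $(0,g)$ in $\X\times C^3(\operatorname{Sym}^2T^*M)$ to $\Y$. Its derivative in $\zeta$ at $(0,g)$ is $-L$.
\end{prop}

\begin{proof}
Composition is a $C^1$-map $C^3\times C^{1,\alpha}\to C^{1,\alpha}$, and $S_y$ is a smooth function of $y$, $a(y)$, $\nabla a(y)$ and $\tilde g(y,-a(y))$. So $B$, $f$ and $G$ are $C^1$-functions of $(\zeta,\tilde g)$, where $G$ is measured by its $C^0$-norm and the norms in \eqref{eq:G}. Smooth functions act smoothly on the Banach algebras $C^{j,\alpha}_0$. By the fundamental theorem of calculus applied to $\Pi$, it follows that $w\in C^{2,\alpha}_0$ and, near $\Sigma$, $w-\Phi(\E p)\in C^{2,\alpha}_\alpha$ depend smoothly on $\zeta$.

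In the coordinates $(y,x)$, with $\mathrm{I\!I}$ the second fundamental form of $N$,
\[
\tau_G(w)=G^{IJ}\big(\partial_I\partial_Jw-\Gamma_{IJ}^{I'}\partial_{I'}w-\mathrm{I\!I}_w(\partial_Iw,\partial_Jw)\big).
\]
We make the following changes in turn.
\begin{itemize}
\item Drop the Christoffel symbols and the terms containing a $y$-derivative.
\item Replace $G^{ij}$ by $\delta^{ij}$, and $w$ by $\Phi(\E p)$.
\item Drop the terms in which a derivative falls on the components of $\E p$.
\end{itemize}
By \eqref{eq:ext} and \eqref{eq:G}, each change is a sum of products of $\rho^{-2}$, a factor in $C^{0,\alpha}_\alpha$ and factors in $C^{0,\alpha}_0$, all of which are $C^1$-functions of $(\zeta,\tilde g)$. The expression left at the end is $\rho^{-2}$ times the tension of the link $\Phi((\E p)(\rho,y))$, which is zero. This proves the first claim.

For $\tilde g=g$, the form of $g$ in the coordinates $(y,x)$ gives $B=O(|a|^2+|\nabla a|^2)$. So the derivative of $\tilde u$ at $\zeta=0$ is $W_\zeta$, pointwise on $M\setminus\Sigma$. The second claim follows from $\tau_G(w)=\tau_g(\tilde u)\circ f$.
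\end{proof}

\subsection{Conservation laws}\label{sec:conservation}

\begin{lem}\label{lem:flux}
Let $\mathcal S$ be the stress-energy tensor of $w$ for the metric $G$, and let $Z$ be a continuous vector field on $M$. The flux of $\mathcal S(Z,\cdot)$ through $\{\rho=\varepsilon\}$ tends to zero with $\varepsilon$.
\end{lem}

\begin{proof}
The flux is $O(\varepsilon^{m-3})$, so we may assume that $m=3$. It is the integral of
\[
\tfrac12|dw|_G^2\,d\rho(Z)-\big\langle dw(Z),dw(\operatorname{grad}_G\rho)\big\rangle
\]
against $\sqrt{\det G}\,\rho^2\,d\omega\,dy$. By \eqref{eq:ext} and \eqref{eq:G}, $dw(\operatorname{grad}_G\rho)=O(\rho^{\alpha-1})$, so the second term does not contribute in the limit. The first term contributes, at each $y\in\Sigma$, a multiple of $Z^i(y)\int|d\Phi(p(y))|^2\omega_i\,d\omega$. This vanishes because $\Phi(p(y))$ is balanced.
\end{proof}

\begin{prop}\label{prop:green}
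For all $\zeta,\zeta'\in\X$ we have $\int_M\langle JW_\zeta,W_{\zeta'}\rangle=\int_M\langle W_\zeta,JW_{\zeta'}\rangle$. The range of $L$ is the $L^2$-orthogonal complement in $\Y$ of the admissible Jacobi fields.
\end{prop}

\begin{proof}
The integrands are $O(\rho^{\alpha-3})$, hence integrable. Take $\tilde g=g$. The energy $e(\zeta)=\frac12\int|dw|_G^2\vol_G$ is then a smooth function of $\zeta$. Denote the derivative in a direction $\zeta'$ by a dot. Away from $\Sigma$ we have $\dot G=\mathcal L_ZG$, where $Z=df^{-1}\dot f$ is continuous on $M$. Integrating by parts and using \eqref{eq:cons},
\[
\dot e=\int\big(\langle dw,\nabla\dot w\rangle+\langle\mathcal S,\nabla Z\rangle\big)\vol_G=-\int\big\langle\tau_G(w),\dot w-dw(Z)\big\rangle\vol_G .
\]
Indeed, the first boundary term at $\rho=\varepsilon$ is $O(\varepsilon^{m-2})$, and the second tends to zero by Lemma \ref{lem:flux}. Evaluate this identity at $s\zeta$, divide by $s$ and let $s\to0$. By Proposition \ref{prop:tension}, the Hessian of $e$ at the origin is $\int\langle JW_\zeta,W_{\zeta'}\rangle$. This expression is therefore symmetric.

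It follows that the range of $L$ lies in the stated subspace, which has codimension $\dim\ker L$. Equality follows from Proposition \ref{prop:fredholm}.
\end{proof}

\subsection{Proof of the deformation theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:def}]
By condition 3, there are Killing fields $\xi_1,\dots,\xi_d$ whose pull-backs form a basis of the admissible Jacobi fields. Restrict $\zeta$ to a closed complement of $\ker L$. By Propositions \ref{prop:tension} and \ref{prop:green}, the Implicit Function Theorem gives, for $\tilde g$ near $g$, a solution $(\zeta,c)$ of
\[
\mathcal T(\zeta,\tilde g)=\sum_ic_i\,\xi_i\circ u
\]
which tends to zero as $\tilde g\to g$. By \eqref{eq:cons} and the bound $|dw|=O(\rho^{-1})$,
\[
\int\langle\tau_G(w),\xi_j\circ w\rangle\vol_G=0,\qquad j=1,\dots,d.
\]
Since $\pi_u\colon w^*TN\to u^*TN$ is invertible, this is a linear system for $c$. Its matrix is close to the Gram matrix of the $\xi_i\circ u$, so $c=0$.

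Thus $\tilde u$ is harmonic, hence smooth, away from $f(\Sigma)$. It is discontinuous at each point of $f(\Sigma)$, because the maps $\Phi(p(y))$ are non-constant. The bound on $dw$ shows that it has finite energy and is weakly harmonic on $M$. It is stationary by Lemma \ref{lem:flux}, since $f$ pulls smooth vector fields back to continuous ones. Finally, \eqref{eq:close} holds because $w\to u$ in $C^{2,\alpha}_0$.
\end{proof}

\section{Models for the tangent maps}\label{sec:links}

This section checks conditions 1 and 2 for standard links. Most of the spectral information is in \cite[\S5]{GL}. We add the radial links in codimension $3$, and the M\"obius images of the Hopf fibration, which are the links of holomorphic pencils.

\begin{prop}\label{prop:links}
A smooth family of standard links satisfies conditions 1 and 2 of Theorem \ref{thm:def}. The space $K_y$ contains the pull-backs of the Killing fields of $N$, and for links of radial type it contains nothing else.
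\end{prop}

\begin{proof}
Let $K_y$ be the tangent space to the orbit of $\varphi_y$ under $\mathrm{SO}(k+1)$ in the radial case, and under $\mathrm{SO}(\nu_y)\times\mathrm{PGL}(k+1,\C)$ in the Hopf case. Its dimension is locally constant in $y$. The orbit consists of harmonic maps, which are balanced because their energy densities are even. We define $\Phi(p)$ by exponentiating the shortest element of the Lie algebra which induces $p$. This gives condition 2.

The Jacobi operator of the identity of $\Sp^k$ is the Hodge Laplacian on one-forms minus $2(k-1)$. It is positive on the orthogonal complement of the conformal gradient fields $T_y$ and the Killing fields $K_y$, and these two spaces are orthogonal \cite{Smi}. This includes the case $k=2$, where both lie in the kernel. By \cite[\S5]{GL}, the Hopf fibration $\Sp^{2k+1}\to\CP^k$ has index $2k+2=\dim T_y$, and its Jacobi fields are exactly the elements of $K_y$. For $k=1$ the nullity is $8$.

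It remains to show that the index and nullity are unchanged when the Hopf fibration $\Sp^3\to\CP^1$ is followed by a M\"obius transformation $\gamma$. Give $\CP^1$ curvature $4$, and let $\ell$ be the dilation factor of $\gamma$. Decompose variations into Fourier modes along the fibres. A mode of weight $j$ is a section $v$ of $\gamma^*T\CP^1\otimes\mathcal O(j)\simeq\mathcal O(j+2)$, a bundle with curvature density $b=4\ell^2+2j$. Up to a positive constant, its second variation is
\[
\int_{\CP^1}|\nabla v|^2+(j^2-4\ell^2)|v|^2=\int_{\CP^1}\big\langle(\nabla^*\nabla-b)v,v\big\rangle+j(j+2)|v|^2 .
\]
By the Bochner--Kodaira formula, $\nabla^*\nabla-b=2\bar\partial^*\bar\partial$, and its non-zero eigenvalues are at least $2\min(b+4)$. For $j=-1$ this bound exceeds $4$. So the negative space is $H^0(\mathcal O(1))$, of real dimension $4$, and the kernel is $H^0(\mathcal O(2))\oplus H^0(\mathcal O)$, of real dimension $8$.
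\end{proof}

\section{Examples from submersions}\label{sec:examples}

We now fix the map and regard the metric as the unknown. Section \ref{sec:strategy} solves the resulting linear equation. We use it to remove Jacobi fields in Section \ref{sec:nondeg}, and to construct harmonic maps in Section \ref{sec:classes}.

\subsection{General strategy}\label{sec:strategy}

In this section, a \emph{tensor} is a smooth symmetric contravariant $2$-tensor with values in densities. Since $\dim M\geq3$, the assignment $g\mapsto g^{-1}\otimes\vol_g$ is a bijection from metrics to positive definite tensors, and we identify the two. For a tensor $\sigma$, define a $u^*TN$-valued density $\delta_u\sigma$ and a quadratic form $Q_\sigma$ by
\begin{align*}
\int\langle\delta_u\sigma,W\rangle&=\int\sigma^{IJ}\langle\partial_Iu,\nabla_JW\rangle,\\
Q_\sigma(W)&=\int\sigma^{IJ}\big(\langle\nabla_IW,\nabla_JW\rangle-\langle\mathrm{Rm}_h(W,\partial_Iu)\partial_Ju,W\rangle\big),
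\end{align*}
where $W$ or $\sigma$ has compact support in $M\setminus\Sigma$. Both are linear in $\sigma$. If $\sigma$ is a metric, then $\delta_u\sigma=-\tau(u)\vol$, and $Q_\sigma$ is the quadratic form of $J$.

We call $\sigma$ \emph{vertical} if $du\,\sigma=0$, and \emph{null} if $du\,\sigma\,du^{\mathsf T}=0$. Vertical tensors satisfy $\delta_u\sigma=0$. If $\sigma$ has compact support in an open set where $u$ is a submersion, let $u_*\sigma$ be the fibre integral of $du\,\sigma\,du^{\mathsf T}$. Writing $\delta$ and $\bar Q$ for the above objects in the case of the identity map of $N$, we have
\begin{equation}\label{eq:push}
u_*\delta_u\sigma=\delta(u_*\sigma),\qquad Q_\sigma(\xi\circ u)=\bar Q_{u_*\sigma}(\xi)
\end{equation}
for every vector field $\xi$ on $N$.

An open set $\Omega$ is \emph{flexible} if $u\colon\Omega\to N$ is a surjective submersion with connected fibres. Every tensor $\bar\sigma$ on $N$ then has a \emph{lift} $\sigma$, compactly supported in $\Omega$, with $u_*\sigma=\bar\sigma$ and with $\sigma\geq0$ if $\bar\sigma\geq0$. To obtain it, multiply the horizontal lift of $\bar\sigma$ by a non-negative, compactly supported fibre density of integral one. If $u$ is conically singular with standard links, a thin punctured tube around a component of $\Sigma$ is flexible. Indeed, on each level set of $\rho$ in this tube, $u$ is $C^1$-close to the fibration $\varphi$, whose fibres are connected.

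\begin{lem}\label{lem:null}
Let $u$ be a submersion on an open set $\Omega$. All supports below are compact subsets of $\Omega$.
\begin{enumerate}
\item[(i)] If the fibres of $u|_\Omega$ are connected, every $u^*TN$-valued density $\vartheta$ with $u_*\vartheta=0$ equals $\delta_u\sigma$ for a null tensor $\sigma$.
\item[(ii)] If $\sigma$ is null and $\sigma_0$ is a metric on $M$, there is a vertical tensor $\sigma'$ such that $\sigma_0+\sigma+\sigma'$ is a metric.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Using a partition of unity on $N$, we may assume that $\vartheta$ is supported in a product $U\times V\subset\Omega$ on which $u$ is the first projection, with $V$ connected and $TU$ trivialised by an orthonormal frame $e_a$. The components $\vartheta_a$ have zero integral over each fibre. By the compactly supported de Rham theorem with parameters, $\vartheta_a=-\dv Z_a$ for vector densities $Z_a$ tangent to $V$. The tensor $\sigma=\sum_a(e_a\otimes Z_a+Z_a\otimes e_a)$ is null. Since $e_a\circ u$ is parallel along the fibres, $\sigma^{IJ}\langle\partial_Iu,\nabla_JW\rangle=\sum_aZ_a\langle e_a,W\rangle$. Hence $\delta_u\sigma=\vartheta$.

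(ii) Choose a vertical $\sigma'\geq0$ which, over the support of $\sigma$, vanishes only on the covectors pulled back from $N$. On those covectors $\sigma_0+\sigma$ is positive. By compactness, a large multiple of $\sigma'$ works.
\end{proof}

\begin{prop}\label{prop:glue}
Let $u\colon M\setminus\Sigma\to N$ be smooth with $|du|=O(\rho^{-1})$. Let $\Omega$ be an open set on which $u$ is a submersion, containing disjoint flexible sets $\Omega_1,\dots,\Omega_r$. Let $\sigma_0$ be a metric on $M$ such that $\vartheta=\delta_u\sigma_0$ has compact support in $\Omega$. Assume one of the following.
\begin{enumerate}
\item[(a)] $\Omega=\bigcup\Omega_i$, and $\int_{\Omega_i}\langle\vartheta,\xi\circ u\rangle=0$ for each $i$ and each Killing field $\xi$.
\item[(b)] Every component of every fibre of $u|_\Omega$ meets $\bigcup\Omega_i$, and at least one fibre is connected.
\end{enumerate}
Then $u$ is harmonic for a metric which equals $\sigma_0$ outside a compact subset of $\Omega$.
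\end{prop}

\begin{proof}
Assume (a). The operator $\delta$ is the adjoint of the Killing operator of $N$, which has injective symbol. So there is $\bar\sigma_i$ with $\delta\bar\sigma_i=-u_*(\vartheta|_{\Omega_i})$. Adding a large multiple of $h^{-1}\otimes\vol_h$, we may assume $\bar\sigma_i\geq0$. Let $\sigma_i\geq0$ be a lift to $\Omega_i$. By \eqref{eq:push} and Lemma \ref{lem:null}(i), $\vartheta+\sum\delta_u\sigma_i$ is cancelled by a null tensor. Lemma \ref{lem:null}(ii) restores positivity.

Assume (b). It suffices to change $\vartheta$, by images of null tensors, into a density as in (a). Two points in the same component of a fibre lie in a common product $U\times V\subset\Omega$ with $V$ connected. By Lemma \ref{lem:null}(i), we can therefore move a density supported near the first point to a neighbourhood of the second, keeping its push-forward. Using a partition of unity, we move all of $\vartheta$ into $\bigcup\Omega_i$.

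For $i>1$, choose a point of $\Omega_i$ on the connected fibre. A non-zero Killing field does not vanish on an open set. So there is a density supported near this point which has the same pairings with the Killing fields as $\vartheta|_{\Omega_i}$. We move this density to $\Omega_1$. The pairings over $\Omega_i$ now vanish for $i>1$. Their sum over all $i$ has not changed, and it is zero by \eqref{eq:cons} and the bound on $du$. So they vanish for $i=1$ as well.
\end{proof}

\subsection{Removing Jacobi fields}\label{sec:nondeg}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
Conditions 1 and 2 hold by Proposition \ref{prop:links}. Let $\Omega$ be a flexible punctured tube around one component of $\Sigma$. Let $\mathcal Z$ be the space of tensors $\sigma'$ with compact support in $\Omega$ and $\delta_u\sigma'=0$. Adding a small element of $\mathcal Z$ to $g$ keeps $u$ harmonic and does not change the admissible variations. Among the resulting metrics in a given open $C^\infty$-neighbourhood of $g$, choose $\sigma$ for which the space $\mathcal N$ of admissible Jacobi fields has least dimension.

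We claim that
\begin{equation}\label{eq:vanish}
Q_{\sigma'}(W)=0\qquad\text{for all }W\in\mathcal N,\ \sigma'\in\mathcal Z .
\end{equation}
For small $s$, the operators $L$ of the metrics $\sigma+s\sigma'$ form a continuous Fredholm family. By minimality and upper semicontinuity their kernels have constant dimension, so they vary continuously. Thus $W$ is a limit of admissible Jacobi fields $W_s$ for these metrics. Pair the equation for $W_s$ with $W$. The part involving $\sigma$ vanishes by Proposition \ref{prop:green}, which leaves $sQ_{\sigma'}(W_s,W)=0$. Dividing by $s$ and letting $s\to0$ proves the claim.

Let $W\in\mathcal N$. Applying \eqref{eq:vanish} to vertical tensors shows that $W$ is parallel along the fibres in $\Omega$. Hence $W=\xi\circ u$ on $\Omega$ for a vector field $\xi$ on $N$. It suffices to show that $\xi$ is Killing, because $W=\xi\circ u$ on the connected set $M\setminus\Sigma$ then follows by unique continuation.

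Suppose that the links are of radial type. As $W$ is bounded on $\Omega$, its component $a$ vanishes there, and $\xi\circ\varphi_y=p(y)\in K_y$. So $\xi$ is Killing by Proposition \ref{prop:links}.

Suppose that they are of Hopf type. By Lemma \ref{lem:null}(i), every tensor $\bar\sigma$ on $\CP^k$ with $\delta\bar\sigma=0$ is the push-forward of an element of $\mathcal Z$. So $\bar Q_{\bar\sigma}(\xi)=0$ for all such $\bar\sigma$. For $\bar\sigma=h$, this form is a positive multiple of $\int|\bar\partial\xi|^2$ \cite{Smi}, so $\xi$ is holomorphic. Pull-backs of Killing fields belong to $\mathcal N$. After subtracting one, we may assume that $\xi$ is the gradient of $\langle Hz,z\rangle/|z|^2$ for a Hermitian matrix $H$.

If $\xi\neq0$, take two eigenvectors of $H$ with different eigenvalues, and let $c$ be the equator of the projective line joining them. Along $c$, the field $\xi$ is non-zero, parallel and normal to $c$. Hence $\bar Q_{\bar\sigma}(\xi)<0$ for the tensor-valued measure $\bar\sigma=\dot c\otimes\dot c\,dt$, which satisfies $\delta\bar\sigma=0$ because $c$ is a closed geodesic. Average $\bar\sigma$ over the isometry group, with a smooth weight concentrated near the identity. This gives a smooth tensor with the same two properties, a contradiction.
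\end{proof}

\subsection{Lefschetz pencils and arbitrary homotopy classes}\label{sec:classes}

Let $u_0$ have standard singularities. Near a component $\Sigma_i$, the section $s$ identifies $M$ with a disc bundle in $\Sigma_i\times\R^{k+1}$ or in $L^{\oplus(k+1)}|_{\Sigma_i}$, and $u_0$ with the map $x/|x|$ or $[x]$. Give this bundle the product metric, or the metric defined by a unitary connection on $L$. We call it the \emph{model metric}. The fibres are flat and totally geodesic, and $u_0$ is constant along horizontal geodesics. So $u_0$ is harmonic near $\Sigma$ for the model metric, with standard links. Its restriction $\varphi$ to the sphere bundle $Y_i$ is harmonic and has constant energy density.

By a \emph{Lefschetz pencil} we mean a map to $\CP^1$ with standard singularities of the form $[s]$ and with the following properties. It has finitely many critical points. Near each of them it is $\sum z_j^2$, in some complex chart on $M$ and a holomorphic coordinate on $\CP^1$. Its regular fibres are connected, and every component of a fibre with its critical points removed accumulates on $\Sigma$. The pencils of \cite{Don} have these properties.

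\begin{proof}[Proof of Theorem \ref{thm:exist}]
By Theorem \ref{thm:dense}, it is enough to make $u$ harmonic for a metric which is the model metric near $\Sigma$.

For (ii), let $\sigma_0$ be the model metric near $\Sigma$ and the flat metric of the chart near each critical point. Apply Proposition \ref{prop:glue}(b), with $\Omega$ the set of regular points of $u_0$ and $\Omega_i$ the punctured tubes.

For (i), we adapt the method of \cite{EF}. Remove a thin tube around $\Sigma$ to obtain a manifold $X$ with boundary $Y=\bigcup Y_i$. Choose a metric on $X$ with a product collar $C=[0,\ell]\times Y$ on which $u_0=\varphi$, where $\{0\}\times Y=\partial X$. The small length $\ell$ is fixed below. Let $\eta_\varepsilon$ be smooth positive functions with $\eta_\varepsilon=1$ on $C$ and $\int_{X\setminus C}\eta_\varepsilon\to0$. Fix $q>\dim M+1$ and minimise
\[
\int_X\eta_\varepsilon\,(1+|du|^2)^{q/2}
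\]
among the $W^{1,q}$-maps which are homotopic to $u_0$ through maps whose restriction to each $Y_i$ has the form $\gamma_i\circ\varphi$, with $\gamma_i$ an isometry of $N$. A minimiser $u_\varepsilon$ exists, because $W^{1,q}$ embeds compactly in $C^0$.

The map $(u_\varepsilon,\mathrm{id})\colon X\times\Sp^1\to N\times\Sp^1$ is weakly $q$-harmonic for a metric conformal to the product. By Morrey's inequality and the uniqueness of $q$-harmonic maps with small range \cite{FR}, it minimises the $q$-energy on small balls. It is therefore $C^{1,\theta}$ in the interior for some $\theta>0$ \cite{HL1}. The estimates are uniform in $\varepsilon$ on compact subsets of the interior of $C$, where the metric is fixed and the energy is bounded. As the differential of this map never vanishes, the equation is non-degenerate and $u_\varepsilon$ is smooth in the interior. It is harmonic for the tensor obtained by multiplying that of the metric by $\eta_\varepsilon(1+|du_\varepsilon|^2)^{q/2-1}$. Varying $\gamma_i$ shows that, for every Killing field $\xi$, the current $\langle du_\varepsilon,\xi\rangle$ has zero flux through the slices $\{r\}\times Y_i$.

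Let $\psi=\gamma_i\circ\varphi$ be the boundary value of $u_\varepsilon$, extended to $C$ independently of $r$. The vector $\Delta\psi$ is normal to $N$ and $\partial_r\psi=0$. Integration by parts and the Poincar\'e inequality in $r$ give, for $\ell$ small,
\[
\int_{C_i}|du_\varepsilon|^2-|d\psi|^2\geq\int_{C_i}|d(u_\varepsilon-\psi)|^2-c\,|u_\varepsilon-\psi|^2\geq\frac12\int_{C_i}|d(u_\varepsilon-\psi)|^2
\]
on each component $C_i$ of $C$. The function $(1+s)^{q/2}$ is convex and $|d\psi|$ is constant on $C_i$. Comparison with $u_0$ therefore shows that the left-hand sides tend to zero. Hence $u_\varepsilon-\psi\to0$ in $C^1$ on compact subsets of the interior of $C$.

Fix a small $\varepsilon$. Use a cut-off function and $\Pi$ to pass from $\psi$ for $r\leq\ell/3$ to $u_\varepsilon$ for $r\geq2\ell/3$. Extend the result over the tube by $\gamma_i\circ u_0$, and call it $u$. For $\ell/4<r<3\ell/4$, the restriction of $u$ to each slice is $C^1$-close to $\psi$. So the sets $\Omega_i=(\ell/4,3\ell/4)\times Y_i$ are flexible. Let $\sigma_0$ be the model metric on the tube and for $r\leq\ell/3$, and the metric found above from $r=2\ell/3$ onwards. The Killing currents have zero flux through both ends of $\Omega_i$. By \eqref{eq:cons}, Proposition \ref{prop:glue}(a) applies.
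\end{proof}

\section{Singular maximisers of the first eigenvalue}\label{sec:eigen}

This section proves Theorem \ref{thm:eigen}. We first construct a harmonic map which is singular along $\Sigma=\partial F$ and has all its critical values in an open hemisphere. We then change the metric so that its components become first eigenfunctions, and we conclude with a version of Hersch's argument \cite{Her}. Throughout, $z$ is the last coordinate on $\Sp^k$.

\subsection{Construction of the map}

\begin{lem}\label{lem:cap}
There are a map $u\colon M\setminus\Sigma\to\Sp^k$ with standard singularities, a metric $\sigma_0$ and a smooth compact domain $X\subset M\setminus\Sigma$ with the following properties.
\begin{enumerate}
\item[(i)] The map $u$ is harmonic for $\sigma_0$, which is the model metric near $\Sigma$.
\item[(ii)] We have $z\circ u\geq1/4$ on $X$.
\item[(iii)] The map $u$ is a submersion on $\Omega=M\setminus(\Sigma\cup X)$ and near $\partial X$. Every component of a fibre of $u|_\Omega$ accumulates on $\Sigma$, and the fibres over $\{z<1/4\}$ are connected.
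\end{enumerate}
\end{lem}

\begin{proof}
The Pontryagin--Thom construction gives a map with standard singularities along $\Sigma$ which has $F\setminus\Sigma$ as a regular fibre over the south pole. The nearby fibres are also regular and connected. Compose this map with a large conformal dilation of $\Sp^k$, which we let depend on $\rho$ so that it is the identity near $\Sigma$. After rescaling $\rho$, we obtain a map $u_0$ equal to $x/|x|$ on $\{\rho\leq3\}$, whose fibres over $\{z\leq1/2\}$ are regular and connected.

Choose a smooth function $\theta(\rho)$ with $\theta(1)>1$, $\theta'<0$ for $\rho<2$, and $\theta=1/4$ for $\rho\geq2$. For small $s\geq0$, the set $X_s=\{z\circ u_0\geq\theta(\rho)+s\}$ is a smooth compact domain. Give $X_0$ any metric. Since $\{z\geq1/4\}$ is a ball of radius less than $\pi/2$, there is a smooth harmonic map $u_1\colon X_0\to\{z\geq1/4\}$ equal to $u_0$ on $\partial X_0$ \cite{HKW}.

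We claim that the maps $u_r=\Pi((1-r)u_0+ru_1)$, $0\leq r\leq1$, are submersions along $\partial X_0$. Where $\rho<2$, their common restriction to $\partial X_0$ is already a submersion. Where $\rho\geq2$, the differential of this restriction has image $\ker dz$. There, the inward derivative of $z\circ u_0$ is positive. So is that of the non-constant superharmonic function $z\circ u_1$, by Hopf's lemma. This proves the claim.

Near $\partial X_0$ we can therefore solve $du_r(Z_r)=-\partial_ru_r$, with $Z_r=0$ on $\partial X_0$. After a cut-off, the flow of $Z_r$ gives a diffeomorphism $\Psi$ of $X_0$ such that $u_1\circ\Psi=u_0$ near $\partial X_0$. Let $u=u_1\circ\Psi$ on $X_0$ and $u=u_0$ elsewhere. Let $X=X_s$, with $s>0$ so small that $u=u_0$ on $\Omega$ and near $\partial X$. Then (ii) and (iii) hold, since each fibre of $u|_\Omega$ is either a whole connected fibre of $u_0$ or the product of $\Sigma$ with an interval $0<\rho<\rho_0$.

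The map $u$ is harmonic on $X_0$ for the pulled-back metric, and on $\{\rho\leq1\}$ for the model metric. Join these metrics arbitrarily. Proposition \ref{prop:glue}(b) then gives (i).
\end{proof}

\subsection{Construction of the metric}

For a tensor $\sigma$, define a quadratic form on $H^1(M)$ by
\[
\q_\sigma(\psi)=\int\sigma(d\psi,d\psi)-\psi^2\sigma(du,du).
\]
Near $\Sigma$ we have $|du|^2=k\rho^{-2}$. Since $k\geq6$, the number $k$ is smaller than the Hardy constant $(k-1)^2/4$ of $\R^{k+1}$. So if $\sigma$ is a metric proportional to $\sigma_0$ near $\Sigma$, then $\q_\sigma+c\|\cdot\|_{L^2}^2$ is the square of an equivalent norm on $H^1$ for large $c$. We call a form with this property \emph{elliptic}. An elliptic form is weakly lower semicontinuous, and it is coercive on every closed subspace on which it is positive definite.

\begin{lem}\label{lem:penalty}
Let $\q$ be an elliptic form, and let $0\leq\mathfrak p_1\leq\mathfrak p_2\leq\cdots$ be bounded forms on a closed subspace of $H^1$. Suppose that $\q(\psi)>0$ for every $\psi\neq0$ in this subspace with $\sup_j\mathfrak p_j(\psi)<\infty$. Then $\q+\mathfrak p_j$ is positive definite on the subspace for large $j$.
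\end{lem}

\begin{proof}
Otherwise there are $\psi_j$ with $\|\psi_j\|_{L^2}=1$ and $(\q+\mathfrak p_j)(\psi_j)\leq0$. They are bounded in $H^1$. A weak limit $\psi$ is non-zero, and by lower semicontinuity $(\q+\mathfrak p_j)(\psi)\leq0$ for every $j$. This contradicts the hypothesis.
\end{proof}

Let $\sigma_1=\eta(\rho)\sigma_0$, where $\eta\geq0$ equals $1$ near $\Sigma$ and is supported in a tube on which $u=x/|x|$ and $\sigma_0$ is the model metric. Then $\delta_u\sigma_1=0$, since $\partial_\rho u=0$. Let $H'\subset H^1(M)$ consist of the functions which are orthogonal to $1$ and to the components of $u$ for the measure $\sigma_1(du,du)$. These $k+2$ functions span a complement of $H'$.

\begin{lem}\label{lem:gap}
For every sufficiently large $\Lambda$, there is a vertical tensor $\sigma'\geq0$ with compact support in $\Omega$ such that $\q_\sigma$ is coercive on $H'$, where $\sigma=\sigma_0+\Lambda\sigma_1+\sigma'$.
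\end{lem}

\begin{proof}
Let $H''\subset H'$ be the closed subspace of functions whose derivative along the fibres vanishes on $\Omega$. Near a component $\Sigma_i$, a function $\psi\in H''$ equals $\psi_i\circ u$ with $\psi_i\in H^1(\Sp^k)$. By Lemma \ref{lem:cap}(iii), the $\psi_i$ determine $\psi|_\Omega$, and they all agree on $\{z<1/4\}$. Put $\bar\q(\psi_i)=\int_{\Sp^k}|d\psi_i|^2-k\psi_i^2$. There are constants $c_i>0$ such that
\[
\q_{\sigma_1}(\psi)=\sum_ic_i\,\bar\q(\psi_i)=\sum_ic_i\big(\bar\q(\bar\psi)+\bar\q(\psi_i-\bar\psi)\big),\qquad\bar\psi=\frac{\sum c_i\psi_i}{\sum c_i}.
\]
Since $\psi\in H'$, the function $\bar\psi$ is orthogonal to the spherical harmonics of degree at most one. The functions $\psi_i-\bar\psi$ are supported in $\{z\geq1/4\}$, whose first Dirichlet eigenvalue exceeds $k$. Hence $\q_{\sigma_1}\geq0$ on $H''$, with equality only if $\psi\in H^1_0(X)$. In that case, as $z\circ u$ is a positive solution of $d^*d(z\circ u)=|du|^2z\circ u$ on $X$,
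\[
\q_{\sigma_0}(\psi)=\int_X(z\circ u)^2\Big|d\frac\psi{z\circ u}\Big|^2>0\qquad\text{unless }\psi=0 .
\]
By Lemma \ref{lem:penalty}, $\q_{\sigma_0+\Lambda\sigma_1}$ is positive definite on $H''$ for large $\Lambda$.

Now choose an increasing sequence of non-negative vertical tensors $\sigma_j'$, compactly supported in $\Omega$, which tends to infinity in all fibre directions, locally uniformly. For $\psi\in H'$, the sequence $\q_{\sigma'_j}(\psi)=\int\sigma_j'(d\psi,d\psi)$ is bounded only if $\psi\in H''$. A second application of Lemma \ref{lem:penalty} finishes the proof.
\end{proof}

\subsection{Uniqueness of the maximiser}

For $a$ in the open unit ball of $\R^{k+1}$, consider the conformal map
\[
\gamma_a(x)=\frac{1-|a|^2}{|x+a|^2}(x+a)+a
\]
of $\Sp^k$, and put $e_1(a)=\int\sigma_1\big(d(\gamma_au),d(\gamma_au)\big)$. This is a constant multiple of $\int_{\Sp^k}|d\gamma_a|^2$, and it tends to zero as $|a|\to1$. It has a strict maximum at $a=0$, by H\"older's inequality and the constancy of $\int|d\gamma_a|^k$. The maximum is non-degenerate by \eqref{eq:transl}. Fix $r,\kappa>0$ such that the Hessian of $e_1$ is negative definite for $|a|\leq r$, and $e_1(a)\leq(1-3\kappa)e_1(0)$ for $|a|\geq r$.

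\begin{proof}[Proof of Theorem \ref{thm:eigen}]
\emph{A comparison map.} Let $n=\dim M$. The $k\times n$ matrices of rank at most $2$ have codimension $(k-2)(n-2)>n$. By transversality, we can perturb $u$ in the interior of $X$ to a map $u^\sharp$ of rank at least $3$ everywhere, with $|\gamma_au^\sharp-\gamma_au|<\sqrt\kappa/2$ for $|a|\leq r$. The fibres of $u^\sharp$ have measure zero.

The $\sigma_0$-energy of $\gamma_au^\sharp$ is bounded uniformly in $a$. Near $\Sigma$ it is a multiple of $e_1(a)$. Elsewhere, we use three components of $u^\sharp$ as local coordinates, together with the bound $|d\gamma_a|(x)\leq c\,\ell/(\ell^2+|x+a/|a||^2)$, where $\ell=1-|a|$. This bounds the energy by a multiple of $\int_{\R^3}\ell^2(\ell^2+|x|^2)^{-2}dx=O(\ell)$.

\emph{The open set of metrics.} Take $\sigma$ as in Lemma \ref{lem:gap}. The map $u$ is harmonic for $\sigma$. The vertical part of $\sigma$ contributes nothing to the energies of $\gamma_au$ and $\gamma_au^\sharp$, and the term $\Lambda e_1(a)$ dominates both. So for large $\Lambda$ the following three properties hold for $(G,w)=(\sigma,u)$, the last one with $2\kappa$ in place of $\kappa$. All norms and integrals are taken with respect to $G$, and $V=|dw|^2$.
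\begin{enumerate}
\item[(A)] The form $\q(\psi)=\int|d\psi|^2-V\psi^2$ is coercive on $H'$, and $1$ and the components of $w$ span a complement of $H'$.
\item[(B)] The function $e(a)=\int|d(\gamma_aw)|^2$ has negative definite Hessian for $|a|\leq r$.
\item[(C)] We have $\int|d(\gamma_au^\sharp)|^2\leq(1-\kappa)\int V$ for $|a|\geq r$.
\end{enumerate}
These properties are preserved when $G$ changes little in $C^0$ and $w$ changes little in the sense of \eqref{eq:close}. For (A), this uses Hardy's inequality. Apply Theorem \ref{thm:dense} to $(u,\sigma)$, and then Theorem \ref{thm:def}. We obtain a non-empty $C^3$-open set of metrics $\tilde g$ such that (A)--(C) hold for $G=f^*\tilde g$ and $w=\tilde u\circ f$. We may also assume that $|\gamma_aw-\gamma_au^\sharp|<\sqrt\kappa$ for $|a|\leq r$, and that $V$ is comparable to $\rho^{-2}$ near $\Sigma$. Since $f$ is a $C^1$-diffeomorphism close to the identity, it remains to show that $V$ is the only maximiser for $G$, up to scaling.

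\emph{The first eigenvalue of $V$.} As $w$ is weakly harmonic, its components lie in the kernel of $\q$. By (A), $\q$ is therefore non-negative on a hyperplane. Since $\q(1)<0$, it is non-negative on the $\q$-orthogonal complement of $1$, which is $\{\int V\psi=0\}$. This space contains the components of $w$. Hence $\lambda_1(V)=1$.

\emph{Comparison with other densities.} Let $\lambda_1(\mu)=1$ and $\int\mu\geq\int V$. We show that $\mu=V$. Let $b(a)$ be the $\mu$-mean of $\gamma_au^\sharp$. Use the components of $\gamma_au^\sharp-b(a)$ as test functions. By (C), for $|a|\geq r$,
\[
(1-|b(a)|^2)\int\mu\leq\int|d(\gamma_au^\sharp)|^2\leq(1-\kappa)\int\mu,
\]
so $|b(a)|\geq\sqrt\kappa$. Since the fibres of $u^\sharp$ have measure zero, $b$ extends continuously to the unit sphere as the identity. So $b/|b|$ has degree one on $\{|a|=r\}$. On that sphere, the $\mu$-mean of $\gamma_aw$ differs from $b(a)$ by less than $\sqrt\kappa$. It must therefore vanish for some $a$ with $|a|<r$.

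The function $e$ is critical at the origin, because $w$ is weakly harmonic. By (B), for this value of $a$,
\[
\int\mu\leq e(a)\leq e(0)=\int V\leq\int\mu .
\]
Hence $a=0$, and the components of $w$ give equality in the inequality $\int\mu\psi^2\leq\int|d\psi|^2$. They therefore satisfy $d^*dw=\mu w$ weakly. As also $d^*dw=Vw$ and $|w|=1$, we conclude that $\mu=V$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Cal} E.~Calabi, \emph{An intrinsic characterization of harmonic one-forms}, in Global Analysis (Papers in Honor of K.~Kodaira), Univ. Tokyo Press, 1969.
\bibitem{Cor} J.~Corvino, \emph{Scalar curvature deformation and a gluing construction for the Einstein constraint equations}, Comm. Math. Phys. \textbf{214} (2000).
\bibitem{Don} S.~K. Donaldson, \emph{Lefschetz pencils on symplectic manifolds}, J. Differential Geom. \textbf{53} (1999).
\bibitem{EF} J.~Eells and M.~J. Ferreira, \emph{On representing homotopy classes by harmonic maps}, Bull. London Math. Soc. \textbf{23} (1991).
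\bibitem{EL} J.~Eells and L.~Lemaire, \emph{Deformations of metrics and associated harmonic maps}, Proc. Indian Acad. Sci. Math. Sci. \textbf{90} (1981).
\bibitem{FR} A.~Fardoun and R.~Regbaoui, \emph{Regularity and uniqueness of $p$-harmonic maps with small range}, arXiv:1203.2101.
\bibitem{GL} D.~Gutwein and T.~Langlais, \emph{Deformations of harmonic maps with conical singularities}, arXiv:2609.20588.
\bibitem{HS} A.~Halavati and L.~Spolaor, \emph{Higher regularity and analyticity of $C^{1,\alpha}$ singular strata}, arXiv:2612.20558.
\bibitem{HL1} R.~Hardt and F.-H. Lin, \emph{Mappings minimizing the $L^p$ norm of the gradient}, Comm. Pure Appl. Math. \textbf{40} (1987).
\bibitem{HL2} R.~Hardt and F.-H. Lin, \emph{Stability of singularities of minimizing harmonic maps}, J. Differential Geom. \textbf{29} (1989).
\bibitem{HM} R.~Hardt and L.~Mou, \emph{Harmonic maps with fixed singular sets}, J. Geom. Anal. \textbf{2} (1992).
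\bibitem{Her} J.~Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris \textbf{270} (1970).
\bibitem{HKW} S.~Hildebrandt, H.~Kaul and K.-O. Widman, \emph{An existence theorem for harmonic mappings of Riemannian manifolds}, Acta Math. \textbf{138} (1977).
\bibitem{KS} M.~Karpukhin and D.~Stern, \emph{Existence of harmonic maps and eigenvalue optimization in higher dimensions}, arXiv:2207.13635.
\bibitem{Li} X.~Li, \emph{Isolated singularities of harmonic maps with generic boundary data}, arXiv:2609.29994.
\bibitem{Par} G.~J. Parker, \emph{Gluing $\mathbb Z_2$-harmonic spinors and Seiberg--Witten monopoles on 3-manifolds}, preprint, 2024.
\bibitem{SU} R.~Schoen and K.~Uhlenbeck, \emph{A regularity theory for harmonic maps}, J. Differential Geom. \textbf{17} (1982).
\bibitem{Smi} R.~T. Smith, \emph{The second variation formula for harmonic mappings}, Proc. Amer. Math. Soc. \textbf{47} (1975).
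\bibitem{Vin} D.~Vinokurov, \emph{Maximizing higher eigenvalues in dimensions three and above}, arXiv:2506.09328.
\end{thebibliography}

\end{document}
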